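\documentclass[a4paper, reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\W}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\wtmod}{\textup{-wtmod}}
\newcommand{\Mod}{\textup{-mod}}
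\newcommand{\YD}{{}^{B}_{B}\mathcal{YD}(\mathcal C)}

\begin{document}

\title[A Kazhdan--Lusztig correspondence for weight modules]{A Kazhdan--Lusztig correspondence for weight modules of toric vertex operator algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The weight modules of $L_k(\fsl_2)$ at an admissible level form a ribbon category that comes from a partially semisimplified quantum group. We show that this is a special case of a general theorem. Let $V$ be a simple self-contragredient vertex operator algebra with a Heisenberg subalgebra of rank $r$. Assume that its associated variety has dimension $2r$ and reduces to a point, and that $V$ has $r$ suitable extremal vectors. Inverting these vectors embeds $V$ in $W\otimes\Pi$, where $W$ is $C_2$-cofinite and $\Pi$ is a half-lattice algebra. The main result is a braided tensor equivalence between the weight modules of $V$ and the Yetter--Drinfeld modules of a finite connected graded Hopf algebra in the category of $W\otimes\Pi$-modules. The proof needs no rationality assumption and no prior knowledge of modules or fusion rules.

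The theorem applies to $L_k(\fsl_3)$ and $L_k(\mathfrak{sp}_{2n})$ at all admissible levels with denominator two, and to subregular $\W$-algebras of $\fsl_{2n}$ and $\mathfrak{so}_{2n+1}$. For $\fsl_3$ we identify the Hopf algebra with the eight-dimensional Nichols algebra of type $A_2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\g$ be a simple Lie algebra and $L_k(\g)$ its simple affine vertex operator algebra at a non-integral admissible level. Its weight modules are in general not lower bounded and have infinite-dimensional conformal weight spaces. Creutzig \cite{C} proved that for $\g=\fsl_2$ they nevertheless form a vertex tensor category in the sense of \cite{HLZ}. He conjectured that they form a ribbon category for every $\g$, and that for $\fsl_2$ this category is governed by a partial semisimplification of quantum $\fsl_{2|1}$. The second conjecture belongs to a program of Semikhatov \cite{ST}: if a logarithmic vertex operator algebra $V$ is realized inside a simpler algebra $A$, then $V$-modules should be the Yetter--Drinfeld modules of a Hopf algebra in the category of $A$-modules.

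For $\fsl_2$ both conjectures are now theorems. Rigidity was proved in \cite{CMY,NORW}. The equivalence was proved by Creutzig and Lentner \cite{CL}, with $A$ the inverse Hamiltonian reduction of Adamovi\'c \cite{Ad}. They follow the strategy that settled the singlet algebras in \cite{CLR}. One has to show that all simple non-local $A$-modules are in fact local, and one has to compare two adjoint functors. For $\fsl_2$ both steps rest on the classification of modules and on explicit fusion rules. Such information is hard to obtain in higher rank. For $L_{-3/2}(\fsl_3)$ a correspondence with quantum $\fsl_3$ at a fourth root of unity was conjectured in \cite{CRR}.

The purpose of this article is to derive the correspondence from hypotheses on the algebra alone.

\begin{definition}\label{def:toric}
Let $V=\bigoplus_{n\in\ZZ_{\ge0}}V_n$ be a simple self-contragredient vertex operator algebra with $V_0=\CC\one$. Let $\h\subset V_1$ be an $r$-dimensional abelian subalgebra which acts semisimply and whose level $\kappa$ is a non-degenerate form. We call $V$ \emph{polarized toric} if the following hold.
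\begin{itemize}
\item[(T)] $V$ is strongly finitely generated, its associated variety $X_V$ has dimension $2r$, and every $\h$-invariant regular function on the reduced zero fibre of $X_V\to\h^*$ is constant.
\item[(P)] There are vectors $e_1,\dots,e_r\in V$, of $\h$-weights $\alpha_i$ and conformal weights $\ell_i$, such that:
\begin{itemize}
\item[--] the $\alpha_i$ are a basis of $\h^*$, and the weights of $V$ lie in $Q=\bigoplus\ZZ\alpha_i$;
\item[--] $L_0-\rho_0\ge0$ on $V$, where $\rho\in\h$ is defined by $\alpha_i(\rho)=\ell_i$;
\item[--] the normally ordered product $e=e_1\cdots e_r$ is not nilpotent.
\end{itemize}
\end{itemize}
\end{definition}

For $L_k(\fsl_2)$ the variety $X_V$ is the nilpotent cone and $e$ is the positive root vector. Set $\ell=\ell_1+\dots+\ell_r$, and write $V\wtmod$ for the category of finitely generated weight modules.

\begin{theorem}\label{thm:intro}
\textup{(Proposition \ref{prop:core}, Theorems \ref{thm:tensor} and \ref{thm:main})}
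Let $V$ be polarized toric.
\begin{enumerate}
\item $V[e^{-1}]\cong W\otimes\Pi$, where $W$ is a simple $C_2$-cofinite vertex operator algebra and $\Pi$ is a half-lattice algebra. Let $\cC$ be the category of finite-length weight modules of $W\otimes\Pi$.
\item $V\wtmod$ is a locally finite vertex tensor category, and it is ribbon.
\item There are a graded Hopf algebra $B=\one\oplus B_1\oplus\dots\oplus B_{2\ell}$ in $\cC$ and an equivalence of braided tensor categories
\[
V\wtmod\ \cong\ \YD .
\]
\end{enumerate}
\end{theorem}

The main statement is the third one. It has the following consequences.
\begin{enumerate}
\item Call the restrictions of objects of $\cC$ \emph{standard modules}. The fusion product of standard modules $P$ and $N$ is filtered by the standard modules $B_j\otimes P\otimes N$, and it is generically their direct sum (Corollary \ref{cor:fusion}). This is the form of the fusion rules predicted for $\fsl_2$ by the Verlinde formula of \cite{CR}.
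\item The top degree of $B$ is known in advance. One can therefore identify $B$ by exhibiting enough screening operators (Proposition \ref{prop:nichols}).
\item The theorem applies to $L_k(\fsl_3)$ and $L_k(\mathfrak{sp}_{2n})$ at every admissible level with denominator two, and to subregular $\W$-algebras of $\fsl_{2n}$ and $\mathfrak{so}_{2n+1}$ (Proposition \ref{prop:examples}).
\item For $L_k(\fsl_3)$ with $k\in-\frac32+\ZZ_{\ge0}$, the algebra $B$ is the Nichols algebra of quantum $\fsl_3$ at a fourth root of unity (Theorem \ref{thm:sl3}). This is the quantum group predicted in \cite{CRR} for $k=-\frac32$.
\end{enumerate}

The idea is to filter every module by the order of vanishing of the field $e(z)$ at $z=0$. Lower bounds for this order add under intertwining operators. This one fact gives finite length, the locality of simple modules of $A=V[e^{-1}]$, and a fibre functor. The two adjoint functors are then compared on generic modules, where the comparison map is a Shapovalov form.

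The categorical frame is that of \cite{CLR,LM,CL}. The localization is modelled on \cite{Ma,Ad}, and the passage to $C_1$-cofinite modules is a version of the Kazama--Suzuki argument of \cite{FST,C}. We also use general theorems of Huang \cite{H} and McRae \cite{Mc2}, and a result of \cite{CMSY}. They are stated where they are needed.

Two questions are not settled here. We do not prove that $B$ is always a Nichols algebra. We also say nothing about the conjecture of \cite{C} when $L_k(\g)$ is not toric.

\subsection{Organization}
Section \ref{sec:modules} introduces the order filtration. Section \ref{sec:ff} constructs the embedding in $W\otimes\Pi$ and proves a finite length statement. Sections \ref{sec:C1} and \ref{sec:tensor} establish the tensor structure. The equivalence is proved in section \ref{sec:KL}, and section \ref{sec:examples} contains the examples.

\section{Vertex operator algebra modules}\label{sec:modules}

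Throughout, $V$ is polarized toric and $\alpha=\alpha_1+\dots+\alpha_r$. We fix an even positive definite form $(\,,)$ on $Q$ and denote by $|\cdot|$ the associated Hermitian norm on $\h^*$. We refer to \cite{HLZ} for weak modules and intertwining operators; the latter may be logarithmic.

\begin{definition}
A \emph{weight module} is a weak module $M=\bigoplus M_{\lambda,\Delta}$ such that $\h$ acts on $M_{\lambda,\Delta}$ by $\lambda\in\h^*$ and $L_0$ has generalized eigenvalue $\Delta$ there. We require that $\dim M_{\lambda,\Delta}<\infty$ and that $\mathrm{Re}\,\Delta$ is bounded below for each $\lambda$.

We call $M$ \emph{bounded} if its weights $(\lambda,\Delta)$ lie in finitely many cosets of $Q\times\ZZ$ and satisfy $\mathrm{Re}\,\Delta\ge-C(1+|\lambda|)$ for some constant $C$.
\end{definition}

The contragredient $M'=\bigoplus M_{\lambda,\Delta}^*$ is again a weight module. We abbreviate $\cD=V\wtmod$. For affine vertex operator algebras this is the category of \cite{C}.

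Call the eigenvalue of $d=L_0-\rho_0$ the \emph{degree} of a vector of $V$. A mode $a_{(n)}$ changes the degree by $d(a)-n-1$. Since degrees are non-negative, the vectors of degree zero form a commutative associative algebra, all their modes commute, and they are annihilated by $L_n$ and $h_n$ for $n>0$ and $h\in\h$. Moreover $e_{(n)}$ lowers the degree for $n\ge0$. The commutator formula therefore gives:
\begin{equation}\label{eq:nil}
\text{every $(d(a)+1)$-fold commutator of $a_{(n)}$ with modes of $e$ vanishes.}
\end{equation}

Write $e(z)=\sum_j e[j]z^j$, so that $e[j]=e_{(-j-1)}$.

\begin{definition}
For a weak module $M$ and $m\in\ZZ$, let $F^mM$ be the space of vectors on which every $e[j]$ with $j<m$ acts nilpotently. We say that $M$ has \emph{order at least $m$} if $F^mM=M$, and that it is \emph{pure of order $m$} if in addition $F^{m+1}M=0$.
\end{definition}

By \eqref{eq:nil} the $F^mM$ form a decreasing chain of submodules, and $F^m(M/F^mM)=0$. The ideal $F^1V$ does not contain $\one$, because $e$ is not nilpotent. Hence $V$ is pure of order zero.

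\subsection{Intertwining operators}

\begin{proposition}\label{prop:add}
Let $M_1,M_2$ have order at least $m_1,m_2$. Then every intertwining operator $\cY$ of type $\binom{M_3}{M_1\,M_2}$ takes values in $F^{m_1+m_2}M_3$.
\end{proposition}

\begin{proof}
After passing to a quotient we may assume $F^{m_1+m_2}M_3=0$. Suppose that $y(z)=\cY(x_1,z)x_2\neq0$. The $e[j]$ with $j<m_i$ commute, act nilpotently on $x_i$, and almost all of them kill $x_i$. We can therefore choose $x_1,x_2$ such that $y(z)$ becomes zero whenever $x_1$ or $x_2$ is replaced by $e[j]x_i$ with $j<m_i$.

The Jacobi identity gives, for all $p,q\in\ZZ$,
\begin{align*}
\sum_{i\ge0}\binom pi(-z)^ie_{(p+q-i)}y(z)
={}&\sum_{i\ge0}\binom qi z^{q-i}\cY(e_{(p+i)}x_1,z)x_2\\
&+\sum_{i\ge0}\binom pi(-z)^{p-i}\cY(x_1,z)e_{(q+i)}x_2 .
\end{align*}
The right side vanishes for $p=-m_1$ and $q\ge-m_2$. Fix a power of $\log z$ and a class of exponents modulo $\ZZ$ that occur in $y(z)$, and let $y_0\neq0$ be the lowest coefficient. Then $e[j]y_0=0$ for all $j<m_1+m_2$, a contradiction.
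\end{proof}

\begin{corollary}\label{cor:dual}
If a non-zero weight module $M$ has order at least $m$ and $M'$ has order at least $m'$, then $m+m'\le0$.
\end{corollary}

\begin{proof}
The adjoint and skew-symmetry operations of \cite{HLZ} turn $Y_M$ into a non-zero intertwining operator of type $\binom{V'}{M\,M'}$. Now use $V'\cong V$ and $F^1V=0$.
\end{proof}

\section{Free field realizations}\label{sec:ff}

\subsection{Localization}
Let $M$ have order at least $m$. Set $u=e[m]$ and $M_u=\CC[u^{\pm1}]\otimes_{\CC[u]}M$. The rule
\[
a_{(n)}u^k=\sum_{i\ge0}\binom ki u^{k-i}(-\operatorname{ad}u)^i(a_{(n)})
\]
makes $M_u$ a weak $V$-module. Indeed $u^{-k}a_{(n)}u^k$ is polynomial in $k$ by \eqref{eq:nil}, so the Jacobi identity extends from $k\ge0$ to all $k\in\ZZ$. The functor $M\mapsto M_u$ is exact. The map $M\to M_u$ has kernel $F^{m+1}M$, and its cokernel has order at least $m+1$.

Let $A=V[e^{-1}]$ be the localization of $V$ for $m=0$. Then $V\subset A$, and
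\begin{equation}\label{eq:A}
A\text{ has order at least }0,\qquad A/V\text{ has order at least }1.
\end{equation}

\begin{lemma}\label{lem:loc}
$A$ is a simple conformal vertex algebra, generated by $V$ and an inverse of $e$. Every $M_u$ is an $A$-module, on which
\begin{equation}\label{eq:power}
e(z)^n=z^{mn}\sum_{i\ge0}\binom ni u^{n-i}\bigl(z^{-m}e(z)-u\bigr)^i,\qquad n\in\ZZ .
\end{equation}
\end{lemma}

\begin{proof}
The polar part of $z^{-m}e(z)$ is nilpotent on each vector. Hence \eqref{eq:power} defines commuting fields on $M_u$, and $e(z)^{-1}$ is the unique inverse of $e(z)$ that commutes with the modes of $e$. For $n\ge0$ the vector $e^n$ has degree zero, so $(z-w)^{d(a)}[e(z)^n,a(w)]=0$. For a fixed vector $x$, every coefficient of $z^{-mn}u^{-n}[e(z)^n,a(w)]x$ is polynomial in $n$. So the same relation holds for $n=-1$. By \cite{Li1} the fields of $V$ and $e(z)^{-1}$ generate a vertex algebra $\cA$ acting on $M_u$.

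Say that a field has height at most $s$ if all its $(s+1)$-fold commutators with modes of $e$ vanish. Every element of $\cA$ has finite height. In the action of $\cA$ on itself, the coefficients $e^{\pm1}[j]$ do not raise the height, and they lower it if $j<0$. The constant term of $Y(e,z)Y(e^{-1},z)=1$ shows that $e[0]e^{-1}[0]$ is unipotent. Thus $\cA$ is a $V$-module of order at least zero on which $e[0]$ is bijective.

It follows that $V\to\cA$ extends to a $V$-linear map $A\to\cA$. By the uniqueness of the inverse it commutes with the modes of $e^{-1}$, so it is surjective. For $M=V$, evaluation on the vacuum is a left inverse, and this defines the vertex algebra structure on $A$. For general $M$ the map $A\to\cA$ intertwines the modes of the generators, so it is a homomorphism. Finally, a non-zero ideal of $A$ meets $V$ and therefore contains $\one$.
\end{proof}

The vectors $e^\gamma=\prod e_i^{n_i}$, for $\gamma=\sum n_i\alpha_i\in Q$, are units of degree zero in $A$. The currents $c_\gamma=e^{-\gamma}\partial e^\gamma$ are additive in $\gamma$. We extend them linearly to $\gamma\in\h^*$ and denote their span by $\mathfrak c$. Then $\h\oplus\mathfrak c$ generates a Heisenberg algebra with the non-degenerate form
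\[
\langle\xi+c_\nu,\xi'+c_{\nu'}\rangle=\kappa(\xi,\xi')+\nu(\xi')+\nu'(\xi).
\]
Together with the $e^\gamma$ it generates the half-lattice algebra $\Pi$, the extension along the isotropic lattice $c_Q$. This is isomorphic to the $r$-th tensor power of the algebra $\Pi(0)$ of \cite{Ad,BDT}.

Let $Q^\vee\subset\h$ be the dual lattice of $Q$ and $\Gamma=(Q^\vee\oplus\mathfrak c)/c_Q$. For $p=\xi+c_\nu\in\Gamma$ there is a simple module $\Pi_p=\Pi e^p$ with $\h$-weights $\kappa(\xi,\cdot)+\nu+Q$. It is pure of order $\alpha(\xi)$, and $e[j]$ is bijective on it exactly for $j=\alpha(\xi)$. These modules form a pointed braided category $\mathrm{Vect}_\Gamma$ with double braiding $\exp(2\pi i\langle p,p'\rangle)$ \cite{ALSW}.

\begin{proposition}\label{prop:core}
$A\cong W\otimes\Pi$, where the commutant $W$ of $\Pi$ is a simple $\ZZ_{\ge0}$-graded $C_2$-cofinite vertex operator algebra. If $M$ is a weight module of order at least $m$, then $M_u=\bigoplus_pN_p\otimes\Pi_p$ for weak $W$-modules $N_p$.
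\end{proposition}

\begin{proof}
We first check that the positive Heisenberg modes are locally nilpotent on $M_u$. For $h\in\h$ and $n>0$, the operator $(\operatorname{ad}h_n)^i(u^{-k})$ is a combination of monomials $u^{-k-l}e[j_1]\cdots e[j_l]$ with $j_a<m$ and $\sum(m-j_a)=ni$. These kill a given vector for large $i$. Since $h_n$ is locally nilpotent on $M$, it is so on $M_u$.

Next, the modes of $e^{\pm\gamma}$ generate a commutative ring $R$ of operators on the subspace that they generate from a given vector, and $e^\gamma(z)$ is a unit of $R((z))$. Modulo any prime of $R$ its logarithmic derivative has at most a simple pole. So the positive modes of $c_\gamma$ are nilpotent in $R$.

Hence $M_u$ is induced from its Heisenberg vacuum space. On this space $e^\gamma(z)$ induces an invertible series $\sum Z_nz^n$, and $\partial e^\gamma=c_\gamma e^\gamma$ gives $c_{\gamma,0}Z_n=nZ_n$. So $c_{\gamma,0}$ is semisimple with integer eigenvalues. The $Z_n$ identify $\h$-weight spaces that differ by $Q$, and therefore $M_u$ is a direct sum of modules $\Pi_p$.

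For $M_u=A$ only $p=0$ occurs, since the polar parts of all $e^\gamma(z)$ are locally nilpotent and the weights lie in $Q$. Thus $A=W\otimes\Pi$. The algebra $W$ is simple, and it is non-negatively graded because $d=L_0$ on it. Let $\omega_\Pi$ be the Heisenberg conformal vector whose $L_1$ agrees with that of $A$ on $\h\oplus\mathfrak c$. Then $\omega-\omega_\Pi$ is a conformal vector of $W$.

Zhu's $C_2$-algebra $R_A=R_W\otimes\CC[Q]\otimes S(\h)$ is a quotient of $R_V[e^{-1}]$. It is therefore finitely generated of Krull dimension at most $2r$, which forces $\dim R_W<\infty$.
\end{proof}

We call $W$ the \emph{core} of $V$. Its finite-length modules form a finite abelian vertex tensor category $W\Mod$, and every weak $W$-module is a sum of such modules, see \cite[Section 2]{Mc1}. The finite-length weight modules of $A$ thus form the braided category
\[
\cC=W\Mod\boxtimes\mathrm{Vect}_\Gamma .
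\]
It is graded by the order, and its objects are bounded as $V$-modules because $c_Q$ is isotropic.

\subsection{Finite length}

\begin{proposition}\label{prop:length}
Every bounded weight module $M$ has finite length. Localization is a bijection from simple bounded modules to simple objects of $\cC$, with inverse the socle.
\end{proposition}

\begin{proof}
Consider the class of all weight modules $N$ whose weights $(\lambda,\Delta)$ occur in $M$. The operator $e[j]$ shifts weights by $(\alpha,\ell+j)$. By boundedness there is an $m_0$ such that, for $j<-m_0$, the operators $e[j]$ and $e_i[j]$ are locally nilpotent on every such $N$ and on $N'$. By Corollary \ref{cor:dual}, a module in the class of order at least $m_0+1$ is zero. We show by descending induction on $m$ that every $N$ in the class of order at least $m$ has finite length. Set $u=e[m]$.

In a strictly monotone sequence of submodules of $N$, only finitely many successive quotients have zero localization. Indeed their direct sum lies in the class and has order at least $m+1$.

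If $N_u$ is a simple $A$-module, then at most one successive quotient has non-zero localization. So $N$ has finite length, and it has a composition factor $S$ with $S_u=N_u$. Every non-zero $V$-submodule of $S_u$ localizes to $S_u$, so any two of them intersect. Thus $S$ is the socle of $S_u$, and it is determined by $S_u$.

Now suppose that $N$ has an infinite strictly monotone sequence of submodules. Infinitely many successive quotients have non-zero localization. Each of these localizations contains a simple $A$-submodule, and by the previous paragraph its preimage has a simple subquotient $S$ of order $m$. Here $S_u=N_p\otimes\Pi_p$ with $N_p$ simple and $p=\xi+c_\nu$, where $\alpha(\xi)=m$ and $\alpha_i(\xi)\ge-m_0$. The weights lie in finitely many cosets of $Q$, so there are only finitely many possibilities for $S_u$. Hence some $S$ occurs infinitely often. This contradicts the finite dimension of weight spaces.

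The second claim follows from the same description of $S$, applied to the simple objects of $\cC$.
\end{proof}

\section{$C_1$-cofiniteness}\label{sec:C1}

In this section $M$ is an object of $\cD$ with weights in a single coset $\lambda_0+Q$. We write $M^\gamma$ for its subspace of $\h$-weight $\lambda_0+\gamma$. For $V$ itself we take $\lambda_0=0$.

\subsection{The standard filtration}
Choose homogeneous strong generators $a^1,\dots,a^s$ of $V$ that include a basis of $\h$. Let $w_i>0$ be the conformal weight and $\beta_i$ the $\h$-weight of $a^i$. Choose a finite-dimensional homogeneous generating subspace $M_0\subset M$ stable under all $h_n$ with $n\ge0$. Choose $n_0>0$ such that $a^i_{(n)}M_0=0$ for $n\ge n_0$.

Following \cite{Li3}, let $G_pM$ be spanned by the $a^{i_1}_{(n_1)}\cdots a^{i_l}_{(n_l)}M_0$ with $\sum w_{i_j}\le p$. The modes commute on $\gr^GM$. So $\gr^GM$ is generated by $M_0$ over the polynomial ring in the symbols $x^i_n$ of $a^i_{(n)}$, $n<n_0$. An element of $C_2(V)$ of conformal weight $w$ lies in $G_{w-1}V$. Hence every homogeneous relation among the $a^i$ in $R_V$ holds on $\gr^GM$ for the series $x^i(z)=\sum_nx^i_nz^{-n-1}$.

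Let $\overline M$ be the quotient of $\gr^GM$ by the images of the $h_n$ with $n<0$. Then $h(z)$ acts as zero on $\overline M$ for all $h\in\h$.

\begin{lemma}\label{lem:count}
There are constants $b,b'>0$ such that for every finite set $S$ of variables there is a constant $C_S$ with the following property. If a monomial of $\h$-weight $\gamma$ acts non-trivially on $\overline M$, and has $p$ factors in $S$ and $q$ factors outside $S$, then
\[
p\le b|\gamma|+b'q+C_S .
\]
\end{lemma}

\begin{proof}
Call a finite set of variables balanced if a non-trivial combination of their weights with non-negative integer coefficients vanishes. By (T), a power of the corresponding invariant monomial in the $a^i$ lies in $\h R_V$. Modulo any prime containing the annihilator of $\overline M$, one of the corresponding Laurent series $x^i(z)$ must therefore vanish. So the product of the variables in a balanced set is nilpotent on $\overline M$.

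Choose $L$ such that the $L$-th power of this product kills $\overline M$ for every balanced subset of $S$. In a monomial that acts non-trivially, the variables of $S$ with exponent at least $L$ form an unbalanced set. Their weights lie in an open half-space, so a sum of $n$ of them has norm at least $n/b$. Here $b$ depends only on the finite set $\{\beta_i\}$. The other variables of $S$ contribute at most $L|S|$ factors. The claim follows with $b'=b\max|\beta_i|$.
\end{proof}

\begin{corollary}\label{cor:bounded}
$\cD$ is the category of bounded weight modules. It is a locally finite abelian category, closed under contragredients, and it contains all standard modules.
\end{corollary}

\begin{proof}
Every variable has conformal weight at least $-n_0$. Let $S$ consist of the variables of conformal weight at most $n_0b'$. A monomial as in Lemma \ref{lem:count} then has conformal weight at least $-n_0p+n_0b'q\ge-n_0(b|\gamma|+C_S)$. The $h_n$ with $n<0$ raise the conformal weight, so $M$ is bounded. Now apply Proposition \ref{prop:length}.
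\end{proof}

\subsection{A Kazama--Suzuki twist}
Let $V_Q=\bigoplus_{\gamma\in Q}\cF_\gamma$ be the lattice vertex operator algebra of the form $(\,,)$, where $\cF_\gamma$ is the Fock module with highest weight vector $|\gamma\rangle$. Set
\[
K=\bigoplus_{\gamma\in Q}V^\gamma\otimes\cF_\gamma\subset V\otimes V_Q,\qquad
\widetilde M=\bigoplus_{\gamma\in Q}M^\gamma\otimes\cF_\gamma .
\]
Then $K$ is a $\ZZ_{\ge0}$-graded vertex operator algebra with $K_0=\CC\one$. The $K$-module $\widetilde M$ is grading-restricted by Corollary \ref{cor:bounded}. The next lemma is a form of the equivalence of \cite{FST}.

\begin{lemma}\label{lem:twist}
The functor $M\mapsto\widetilde M$ is an equivalence from $Q$-graded weak $V$-modules to the weak $K$-modules that are direct sums of $\cF_0$-modules $\cF_\gamma$, $\gamma\in Q$. The map $\cY\mapsto\cY\otimes Y_{V_Q}$ identifies graded intertwining operators of $V$-modules with intertwining operators of $K$-modules.
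\end{lemma}

\begin{proof}
The commutation relations with the modes of $\cF_0$ force a vertex operator or intertwining operator of such $K$-modules to have the form $\cY\otimes Y_{V_Q}$ for a unique $\cY$. Take the Jacobi identity for $a\otimes|\beta\rangle$, $x_1\otimes|\gamma_1\rangle$ and $x_2\otimes|\gamma_2\rangle$, and project onto $|\beta+\gamma_1+\gamma_2\rangle$. In each of the three terms the lattice contributes the appropriate expansion of the same function $\pm w^{(\beta,\gamma_2)}(w-z)^{(\beta,\gamma_1)}z^{(\gamma_1,\gamma_2)}$. This is a unit of $\CC[w^{\pm1},z^{\pm1},(w-z)^{-1}]$, and cancelling it gives the Jacobi identity for $\cY$. The remaining axioms and the converse are immediate.
\end{proof}

Recall that $C_1(\widetilde M)$ is spanned by the $v_{(-1)}x$ with $v\in K$ of positive conformal weight. It contains $v_{(-n)}x$ for all $n\ge1$.

\begin{theorem}\label{thm:C1}
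$\widetilde M/C_1(\widetilde M)$ is finite-dimensional.
\end{theorem}

\begin{proof}
Modulo the creation modes of $\cF_0$ we may identify $\widetilde M$ with $\bigoplus_\gamma M^\gamma$. For $x\in M^{\gamma-\beta_i}$, the vector $(a^i\otimes|\beta_i\rangle)_{(-n)}(x\otimes|\gamma-\beta_i\rangle)$ becomes $\pm a^i_{(-n+(\beta_i,\gamma-\beta_i))}x$. Hence the $\gamma$-component of the $C_1$-quotient is spanned by lifts of non-zero vectors $fx_0\in\overline M$. Here $x_0\in M_0\cap M^{\gamma_0}$, and $f$ is a monomial of weight $\gamma-\gamma_0$ in the variables $x^i_n$ with
\begin{equation}\label{eq:range}
(\beta_i,\gamma-\beta_i)\le n<n_0 .
\end{equation}
For fixed $\gamma$ these are finitely many variables. By Lemma \ref{lem:count} the $\gamma$-component is finite-dimensional.

Set $n_1=n_0+\max|\beta_i|^2$. Let $S$ consist of all variables with $n\ge-n_1b'-\max|\beta_i|^2$; this set does not depend on $\gamma$. A variable satisfying \eqref{eq:range} has $(\beta_i,\gamma)<n_1$, and it has $(\beta_i,\gamma)<-n_1b'$ if it lies outside $S$. Summing over the factors of $f$ gives
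\[
(\gamma-\gamma_0,\gamma)\le n_1p-n_1b'q\le n_1\bigl(b|\gamma-\gamma_0|+C_S\bigr).
\]
Only finitely many $\gamma$ satisfy this inequality.
\end{proof}

\section{Existence of vertex tensor category}\label{sec:tensor}

An object $D$ of a monoidal category is \emph{dualizing} if $\Hom(-\otimes X,D)$ is represented by an object $X'$ for every $X$, and $X\mapsto X'$ is an anti-equivalence. An \emph{r-category} is one whose unit is dualizing \cite{BD}. In a vertex tensor category closed under contragredients, the contragredient of the algebra is dualizing and $X'$ is the contragredient of $X$ \cite{ALSW}. We need two general results.

\begin{theorem}\label{thm:known}
\leavevmode
\begin{enumerate}
\item \textup{\cite[Theorem 1.2]{H}} The $C_1$-cofinite grading-restricted generalized modules of any vertex operator algebra form a vertex tensor category.
\item \textup{\cite[Theorem 1.1, Corollary 1.2]{Mc2}} Consider a $\CC$-linear abelian braided r-category with a twist and a simple unit. An object $X$ is rigid if $\dim\Hom(X'^{\otimes n}\otimes X^{\otimes n},\one)<n!$ for some $n$. The category is rigid if it is locally finite with finitely many simple objects.
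\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:tensor}
$\cD$ is a vertex tensor category. It is ribbon, with twist $\theta=\exp(2\pi iL_0)$ and with duals given by contragredients.
\end{theorem}

\begin{proof}
Every object is a finite direct sum of objects with weights in a single coset. Let $M_1,M_2$ be two of these. By Theorems \ref{thm:C1} and \ref{thm:known}, the fusion product $\widetilde M_1\boxtimes\widetilde M_2$ exists and is $C_1$-cofinite, hence finitely generated. It is spanned by the coefficients of an intertwining operator. So the zero modes of both Heisenberg algebras act semisimply on it, with the sums of the given weights. By Lemma \ref{lem:twist} it equals $\widetilde M_3$ for an object $M_3$ of $\cD$, and $M_3$ represents the intertwining operators from $M_1,M_2$ to objects of $\cD$. We write $M_3=M_1\boxtimes M_2$.

Between highest weight vectors of the Fock modules, a product or iterate of operators $\cY\otimes Y_{V_Q}$ is the corresponding expression in the $\cY$ times an expansion of $\pm\prod z_i^{n_i}\prod(z_i-z_j)^{n_{ij}}$, with integer exponents. This expansion and its inverse converge absolutely in the relevant domain. So convergence and associativity of intertwining operators pass from $K$ to $V$, and the constraints for $K$-modules correspond to those of \cite{HLZ} for $V$-modules. Thus $\cD$ is a vertex tensor category. It is an r-category with simple unit, because $V'\cong V$.

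For rigidity we use the exponential bound of \cite{Mc2}, whose proof we recall. A morphism $f:\widetilde M_1\boxtimes\dots\boxtimes\widetilde M_n\to K$ is determined by the vacuum component $\varphi$ of $f(\cY_1(x_1,z_1)\cdots\cY_{n-1}(x_{n-1},z_{n-1})x_n)$, since $K$ is simple. Let $v\in K$ have positive conformal weight and put $z_n=0$. The residue theorem for $v(w)/(w-z_i)$ expresses $\varphi(\dots,v_{(-1)}x_i,\dots)$ through values of $\varphi$ on vectors of smaller total conformal weight. Hence
\[
\dim\Hom(M_1\boxtimes\dots\boxtimes M_n,V)\le\prod_i\dim\widetilde M_i/C_1(\widetilde M_i)
\]
whenever the base points $\lambda_0$ of the $M_i$ add up to zero. This applies to $M'^{\boxtimes n}\boxtimes M^{\boxtimes n}$, so Theorem \ref{thm:known} shows that $\cD$ is rigid. The twist commutes with contragredients, so $\cD$ is ribbon.
\end{proof}

\section{The Kazhdan--Lusztig correspondence}\label{sec:KL}

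By \cite{HKL,CKM}, $A$ is a commutative algebra in $\cD$. Its modules form a monoidal category $(\cD_A,\otimes)$ with right exact tensor product, and the local modules form the braided subcategory $\cC$. The restriction functor $U:\cD_A\to\cD$ has the monoidal left adjoint $\Sigma=A\boxtimes-$, and $U(\Sigma Y\otimes M)\cong Y\boxtimes UM$.

\subsection{Non-local modules}

\begin{proposition}\label{prop:gr}
For $M\in\cD_A$ the $F^mM$ form a finite filtration by $A$-submodules, and $\gr^mM=F^mM/F^{m+1}M$ is local. The functor $\gr=\bigoplus_m\gr^m:\cD_A\to\cC$ is exact and faithful. The tensor product of $\cC$ is exact.
\end{proposition}

\begin{proof}
The filtration is finite by the proof of Proposition \ref{prop:length}. It is stable under $A$ by \eqref{eq:A} and Proposition \ref{prop:add}.

Let $M$ be pure of order $m$. The action $A\boxtimes M\to M$ and its composite with the double braiding agree on $V\boxtimes M$. Their difference factors through $(A/V)\boxtimes M$, which has order at least $m+1$. So the difference is zero and $M$ is local.

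Since $\cC$ is graded by the order, all composition factors of $\gr^mM$ in $\cD_A$ have order exactly $m$. Thus $F^mM$ is the unique subobject whose factors have order at least $m$ and whose quotient has only factors of smaller order. It follows that $\gr$ is exact and faithful.

Let $P,N\in\cC$ be pure of orders $a,b$. The two actions $A\boxtimes P\boxtimes N\to P\boxtimes N$ agree modulo $F^{a+b+1}$, by the same argument as above. Their coequalizer $P\otimes N$ is pure of order $a+b$. Hence $P\otimes N=\gr^{a+b}(P\boxtimes N)$, which is exact in $N$ because $\cD$ is rigid.
\end{proof}

For $\gamma\in\h^*/Q$, let $\cC_\gamma$ and $\cD_\gamma$ consist of the objects with weights in $\gamma$. Call $\gamma$ \emph{generic} if simple objects of $\cC_\gamma$ of different orders have different twists.

For $t\in\CC$ let $\pi_t=W\otimes\Pi_{tc_\alpha}$. This is an invertible object of order zero, and its double braiding with a pure object of order $m$ in $\cC$ is $\exp(2\pi imt)$. Each $\cC_\gamma$ has countably many simple objects. By the balancing equation, $\gamma+t\alpha$ is therefore generic for all but countably many $t$.

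\begin{proposition}\label{prop:generic}
Let $\gamma$ be generic. Then $U:\cC_\gamma\to\cD_\gamma$ is an equivalence, and $UM\cong U\gr M$ naturally for $M\in\cD_A$ with weights in $\gamma$. The category $\cD$ has enough projective objects.
\end{proposition}

\begin{proof}
A simple object of $\cD$ has the same twist as its localization. So the generalized eigenspaces of $\theta$ decompose every object of $\cD_\gamma$ naturally into summands whose composition factors have a single order. This splits the order filtration, and it shows that there are no morphisms between summands of different orders.

Let $N$ be a generalized eigenspace, of order $m$. Then $N\subset N_u$, and $N_u/N$ has order at least $m+1$ and the same eigenvalue of $\theta$. Hence $N=N_u$ lies in $\cC$. By \eqref{eq:power}, a $V$-linear map between objects of $\cC$ that are pure of the same order is $A$-linear. This proves the first statement.

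Since $\cC_\gamma$ has enough projectives, $\cD$ has a non-zero projective object $R$. Every $Y\in\cD$ is a quotient of the projective object $R'\boxtimes R\boxtimes Y$.
\end{proof}

\subsection{Rigidity}
The core need not be self-contragredient, so its rigidity requires an argument. We use the following results.

\begin{theorem}\label{thm:CMSY}
\textup{\cite{CMSY}} Let $A$ be a commutative algebra with trivial twist in a locally finite ribbon category $\cD$. Then $A'$ is a dualizing object of $\cD_A$ and of its subcategory of local modules. If the category of local modules is rigid and contains all simple objects of $\cD_A$, then $\cD_A$ is rigid.
\end{theorem}

\begin{proposition}\label{prop:rigid}
$A'$ is invertible, and $\cC$ and $\cD_A$ are rigid.
\end{proposition}

\begin{proof}
\noindent\textbf{Step 1:} $A'\otimes A'\neq0$.

Choose $t$ such that the weights of $\pi_t\otimes A'$ are generic. The objects $\Sigma U\pi_t\otimes A'$ and $\Sigma UA'\otimes\pi_t$ both restrict to $\pi_t\boxtimes A'$. By Proposition \ref{prop:generic} they have the same composition factors. Dualizing the surjection $\Sigma UA\to A$ gives a non-zero map $A\to\Sigma UA'$, so $\pi_t$ is one of these factors. By right exactness, $\pi_t$ is then a subquotient of $S\otimes A'$ for some simple $S\in\cC$. If $A'\otimes A'$ were zero, exactness in $\cC$ would give $\pi_t\otimes A'=0$. This is impossible.

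\smallskip
\noindent\textbf{Step 2:} $A'$ is invertible.

We adapt an argument of \cite[Appendix B]{EO}. By Step 1 there is a non-zero morphism $M\otimes A'\otimes A'\to A'$ for some $M$, that is, a non-zero morphism $M\otimes A'\to A$. We may take $M=\Sigma Y$. Since $A'$ is simple, it embeds in $\Sigma(Y')$.

Let $R\in\cD$ be projective. Then $R'$ is projective too, so $\Sigma R\otimes A'\cong(\Sigma R')'$ is injective in $\cD_A$. It embeds in the projective object $\Sigma(R\boxtimes Y')$, and is therefore projective. Let $[A',-]$ be the right adjoint of $-\otimes A'$. It is exact, because
\[
\Hom_\cD(R,U[A',M])=\Hom_{\cD_A}(\Sigma R\otimes A',M)
\]
and $\cD$ has enough projectives. The natural map $M\otimes[A',A]\to[A',M]$ is an isomorphism for the rigid objects $M=\Sigma Y$. By right exactness it is one for all $M$. For $M=A'$ it gives $A'\otimes[A',A]\cong A$. Since $A'$ is local, it commutes with every object, so it is invertible. Its inverse is simple and hence local.

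\smallskip
\noindent\textbf{Step 3:} Rigidity.

By Step 2 the dualizing object $W'$ of $W\Mod$ is invertible. So $W\Mod$ is an r-category \cite{BD}, and it is rigid by Theorem \ref{thm:known}. Hence $\cC$ is rigid. So is $\cD_A$, by Proposition \ref{prop:gr} and Theorem \ref{thm:CMSY}.
\end{proof}

\subsection{The Hopf algebra}
Denote braidings by $\cR$. For $M\in\cD_A$ and $P\in\cC$, the braiding of $\cD$ descends to an isomorphism $\cR_{M,P}:M\otimes P\to P\otimes M$ in $\cD_A$ \cite{CLR}.

\begin{proposition}\label{prop:hopf}
There is a graded Hopf algebra $B=\bigoplus_{j\ge0}B_j$ in $\cC$, with $B_j$ pure of order $j$ and $B_0=\one$, such that $\gr$ induces a tensor equivalence from $\cD_A$ to the category of $B$-modules in $\cC$. Local modules correspond to trivial $B$-modules. If $P\in\cC$ has generic weights, then the action map $\Sigma UP\to P$ corresponds to the augmentation $B\otimes P\to P$ of the free module.
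\end{proposition}

\begin{proof}
The tensor product of $\cD_A$ is exact by Proposition \ref{prop:rigid}. So the product filtration on $M\otimes N$ has quotients $\bigoplus_{a+b=m}\gr^aM\otimes\gr^bN$, and these are pure of order $m$. It is therefore the order filtration, and $\gr$ is a tensor functor. It is the identity on $\cC$.

If $P$ has generic weights, Proposition \ref{prop:generic} gives
\[
\Hom_{\cD_A}(\Sigma UP,M)=\Hom_\cD(UP,UM)=\Hom_\cC(P,\gr M),
\]
and the action map corresponds to $\id_P$. Hence $\gr$ has a left adjoint $L$, given by $LP=\Sigma U(P\otimes\pi_t)\otimes\pi_{-t}$ for suitable $t$.

An exact faithful tensor functor between rigid abelian categories that has a left adjoint is monadic, and its monad is a Hopf monad. The inclusion of $\cC$ gives an augmentation of this monad. By \cite[Section 5]{BLV}, an augmented Hopf monad has the form $B\otimes-$ for a Hopf algebra $B$ in the Drinfeld center of $\cC$. The functor $\gr$ sends $\cR_{M,P}$ to the braiding of $\cC$. So $\cR_{B,P}$ is $B$-linear for trivial $P$, which says that the half-braiding of $B$ is $\cR_{B,-}$. Thus $B$ is a Hopf algebra in $\cC$. It is graded by the order, like every object and morphism of $\cC$.

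Finally $B=\gr L\one$ and $\Hom(L\one,M)=\Hom(\one,\gr^0M)$. Taking $M=L\one/F^0L\one$ shows that $B_j=0$ for $j<0$. Taking $M$ pure of order zero shows that $B_0=\one$.
\end{proof}

\subsection{The equivalence}
Let $\cZ=\YD$. Its objects are objects $Y\in\cC$ with an action $a$ and a coaction $\delta$ of $B$ such that
\begin{equation}\label{eq:YD}
\begin{split}
&(\mu_B\otimes a)(\id\otimes\cR_{B,B}\otimes\id)(\Delta_B\otimes\delta)\\
&\qquad=(\mu_B\otimes\id)(\id\otimes\cR_{Y,B})(\delta a\otimes\id)(\id\otimes\cR_{B,Y})(\Delta_B\otimes\id).
\end{split}
\end{equation}
Here $\mu_B$ and $\Delta_B$ are the product and coproduct.

We recall two standard facts \cite{Be,LW}. First, $\cZ$ is the relative center of the category of $B$-modules. That is, it is the rigid subcategory of the Drinfeld center formed by the objects whose half-braiding with trivial modules is $\cR$. Second, the forgetful functor from $\cZ$ to $B$-modules has an exact right adjoint $I$ with underlying comodule $I(M)=B\otimes M$. A morphism $f:Y\to M$ corresponds to $(\id\otimes f)\delta:Y\to I(M)$. Rigidity implies $I(Y\otimes M)\cong Y\otimes I(M)$ for $Y\in\cZ$.

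By Schauenburg's construction \cite[Theorem 3.7]{CLR}, induction lifts to a braided tensor functor $\Sigma:\cD\to\cZ$.

\begin{theorem}\label{thm:main}
The functor $\Sigma:V\wtmod\to\YD$ is an equivalence of braided tensor categories. It sends the standard module $P$ to $I(P)=B\otimes P$. The top component of $B$ is $B_{2\ell}\cong(A')^{-1}$.
\end{theorem}

\begin{proof}
Let $\eta_M:\Sigma UM\to I(M)$ correspond to the action map $\Sigma UM\to M$.

\smallskip
\noindent\textbf{Step 1:} For each $M\in\cD_A$, the map $\eta_{M\otimes\pi_t}$ is an isomorphism for all but countably many $t$.

Both $\Sigma U$ and $I$ are exact, so we may assume that $M$ is simple. Let $P=M\otimes\pi_t$ have generic weights and set $Y=\Sigma UP$. By Proposition \ref{prop:hopf}, $Y=B\otimes P$ is the free module on its component $P$ of lowest order. The coaction on $P$ is trivial because of the grading. Regard $\eta_P$ as an endomorphism of the object $B\otimes P$. Restrict \eqref{eq:YD} to $B\otimes P$ and project $Y$ onto $P$. This gives
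\[
\id=(\mu_B\otimes\id)(\id\otimes\cR_{P,B})(\eta_P\otimes\id)(\id\otimes\cR_{B,P})(\Delta_B\otimes\id).
\]

On $B_n\otimes P$, decompose $\Delta_B$ into its components $B_n\to B_{n-j}\otimes B_j$. The term with $j=0$ is $\eta_P$ itself. A term with $j>0$ involves $\eta_P$ only on $B_{n-j}\otimes P$. In it $B_j$ winds once around $\pi_t$, which contributes the factor $\tau^j$ with $\tau=\exp(2\pi it)$.

Identify $\operatorname{End}(B\otimes P)$ with the finite-dimensional algebra $\operatorname{End}(B\otimes M)$. By induction on $n$, $\eta_P$ is the value at $\tau$ of a fixed polynomial with constant term $\id$. It is therefore invertible for all but finitely many $\tau$.

\smallskip
\noindent\textbf{Step 2:} $\Sigma$ is fully faithful.

Choose $t$ such that $\eta_{\pi_t}$ is invertible and set $G=U\pi_t$. For $X\in\cD$ the composite
\[
\Hom_\cD(X,G)\to\Hom_\cZ(\Sigma X,\Sigma G)\cong\Hom_\cZ(\Sigma X,I(\pi_t))\cong\Hom_{\cD_A}(\Sigma X,\pi_t)
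\]
is Frobenius reciprocity, so its first arrow is bijective. By rigidity the same holds with $G$ replaced by any $N\boxtimes G$. Every $N\in\cD$ embeds in $N\boxtimes G'\boxtimes G$, and so is the kernel of a morphism between objects of this form. The claim follows from the exactness of $\Sigma$.

\smallskip
\noindent\textbf{Step 3:} $\Sigma$ is essentially surjective.

Let $Y\in\cZ$, and choose $t$ such that $\eta_{\pi_t}$ and $\eta_{Y\otimes\pi_t}$ are invertible. Then $I(\pi_t)$ and $Y\otimes I(\pi_t)\cong I(Y\otimes\pi_t)$ lie in the essential image. Hence so does $Y\otimes I(\pi_t)\otimes I(\pi_t)^*$, which contains $Y$. Applying this to the cokernel as well, we see that $Y$ is the kernel of a morphism between objects of the image. By Step 2 it lies in the image.

\smallskip
\noindent\textbf{Step 4:} The remaining statements.

Uniqueness of adjoints now gives $\Sigma U\cong I$. Since $UA'$ is dual to $UA$, we get $B\otimes A'\cong B^*$ in $\cC$. On a contragredient, $e[j]$ is the transpose of $\pm e[-j-2\ell]$. So $A'$ has order $-2\ell$. Comparing the components of lowest order shows that the top component of $B$ is $B_{2\ell}\cong(A')^{-1}$.
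\end{proof}

\begin{corollary}\label{cor:fusion}
Let $P,N\in\cC$ be pure. The fusion product $P\boxtimes N$ of $V$-modules has a filtration with quotients $B_j\otimes P\otimes N$, $0\le j\le2\ell$. The filtration splits if the weights of $P\otimes N$ are generic.
\end{corollary}

\begin{proof}
We have $P\boxtimes N\cong U(I(P)\otimes N)$. Apply Propositions \ref{prop:gr} and \ref{prop:generic}.
\end{proof}

Write $\mathfrak B(X)$ for the Nichols algebra of $X\in\cC$. If $X$ is simple of order one and there is a non-zero $V$-linear map $A\to X$, such as a screening operator, then $X$ is a quotient of $B_1$. Indeed the map induces a surjection $\Sigma UA\to X$, and $\gr\Sigma UA\cong B$.

\begin{proposition}\label{prop:nichols}
Let $X$ be a quotient of $B_1$. Then $\mathfrak B(X)$ vanishes in degrees above $2\ell$. If $\mathfrak B(X)_{2\ell}\neq0$, then $B\cong\mathfrak B(X)$, and $V$ is the kernel of a $V$-linear map $A\to X$.
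\end{proposition}

\begin{proof}
The Hopf subalgebra $H\subset B$ generated by $B_1$ surjects onto $\mathfrak B(X)$. This gives the first claim.

The object of left integrals of a Hopf algebra in $\cC$ is invertible \cite{BKLT}. In a connected graded Hopf algebra, the top component of a non-zero graded ideal consists of integrals. So every such ideal contains the top component of the algebra.

If $\mathfrak B(X)_{2\ell}\neq0$, then $H_{2\ell}=B_{2\ell}$, and the kernel of $H\to\mathfrak B(X)$ does not contain it. Hence $H=\mathfrak B(X)$. The same argument for the surjection $B^*\to H^*$ gives $H=B$. Finally, the projection $B\to B_1$ induces a morphism $I(\one)\to I(B_1)$. Its components are the maps $B_n\to B_{n-1}\otimes B_1$, which are injective for $n\ge1$ in a Nichols algebra. So its kernel is $\one=\Sigma V$.
\end{proof}

\section{Affine vertex operator algebras and $\W$-algebras}\label{sec:examples}

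\begin{proposition}\label{prop:examples}
The following vertex operator algebras are polarized toric, so that Theorem \ref{thm:intro} holds for them.
\begin{enumerate}
\item $L_k(\fsl_2)$ at non-integral admissible level, $L_k(\fsl_3)$ for $k\in-\frac32+\ZZ_{\ge0}$, and $L_k(\mathfrak{sp}_{2n})$ for $k\in-\frac12+\ZZ_{\ge0}$. As a vertex algebra, the core is the simple minimal $\W$-algebra at level $k$.
\item The simple subregular $\W$-algebras of $\fsl_{2n}$ and $\mathfrak{so}_{2n+1}$, $n\ge2$, at every admissible level $k$ at which they are not $C_2$-cofinite. The core is the simple principal $\W$-algebra at level $k$.
\end{enumerate}
\end{proposition}

\begin{proof}
In the first case $X_V$ is the closure of the minimal nilpotent orbit \cite{Ar}, and its dimension is twice the rank. It consists of the traceless matrices $(x_iy_j)$ in type $A$, and it is $\CC^{2n}/\{\pm1\}$ with Darboux coordinates $x_i,y_i$ in type $C$. In both types the torus invariants are generated by the $x_iy_i$, which vanish on the zero fibre. This is (T). For (P) take the matrix units $e_i=E_{1,i+1}$ in type $A$, and root vectors for $\epsilon_1+\epsilon_i$, $1\le i\le n$, in type $C$. Then $\rho$ is minuscule, so the generators have non-negative degree. The product $e$ does not vanish on $X_V$.

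In the second case the Dynkin grading is integral and $V$ is self-contragredient \cite{AvE}. By \cite{Ar}, $X_V$ is a non-zero conic Poisson subvariety of the surface $xy=h^{2n}$, so it is the whole surface. The space $\h=V_1$ is one-dimensional. The only charged generators are $G^\pm$, both of conformal weight $n$, and $e=G^+$ satisfies (P).

To find the cores, consider the BRST cohomology $H^\bullet$ for the commuting constraints $e_i(z)=1$. The operator $e[0]-1$ is null-homotopic, and it is invertible on $A/V$. So $H^\bullet(V)=H^\bullet(A)=W\otimes H^\bullet(\Pi)=W$, because the complex for $\Pi$ is the product of a Koszul complex and a polynomial de Rham complex. Neither this computation nor the factorization of $A$ uses simplicity, so both apply to the universal algebras. There $H^\bullet$ is the universal minimal, respectively principal, $\W$-algebra. This is the definition for $\fsl_2$ and $\fsl_3$, and it follows from \cite{GJ} in the other cases. The core of $V$ is a simple quotient of it.
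\end{proof}

For $\fsl_2$ we get $B=\one\oplus B_1\oplus B_2$ with $B_2$ invertible, in agreement with \cite{CL}. We now determine $B$ for $\fsl_3$. Here $W$ is the simple Bershadsky--Polyakov algebra, which is trivial for $k=-\frac32$. We have $e_1=E_{12}$, $e_2=E_{13}$ and $\kappa(\xi,\xi')=k\operatorname{tr}(\xi\xi')$. The basis of $\h$ dual to $\alpha_1,\alpha_2$ is $\xi_i=\frac13\mathrm{Id}-E_{i+1,i+1}$. Set $p_i=\xi_i-c_{\kappa(\xi_i,\cdot)}\in\Gamma$.

\begin{theorem}\label{thm:sl3}
Let $k\in-\frac32+\ZZ_{\ge0}$. There is an invertible $W$-module $Z$, a spectral flow of $W$, such that
\[
L_k(\fsl_3)\wtmod\cong\YD,\qquad B=\mathfrak B(X_1\oplus X_2),\qquad X_i=Z\otimes\Pi_{p_i}.
\]
The braiding of $X_1\oplus X_2$ satisfies $q_{11}=q_{22}=q_{12}q_{21}=-1$. As an object,
\[
B\cong(\one\oplus X_1)\otimes(\one\oplus X_1\otimes X_2)\otimes(\one\oplus X_2).
\]
\end{theorem}

\begin{proof}
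\noindent\textbf{Step 1:} Two screening operators.

Let $V^{(2)}\subset A$ be generated by $V$ and $e_2^{-1}$. The fields $\beta=e_1$ and $\gamma=e_2^{-1}E_{23}$ generate a $\beta\gamma$-system in $V^{(2)}$. Its annihilation modes are locally nilpotent on $V^{(2)}$. Indeed all but $\gamma_{(0)}$ lower the degree, and $\gamma_{(0)}$ lowers the $\xi_1$-weight, which is bounded below in each degree. So $V^{(2)}$ is the tensor product of this system and its commutant, and $A$ is obtained by inverting $\beta$.

The screening operator of \cite{FMS} therefore gives a non-zero $V$-linear map $A\to X_1$. Here $X_1$ is the spectral flow \cite{Li2} of $A$ along the current $\phi_1=-{:}\beta\gamma{:}$, which has level $-1$. This flow replaces $e_1(z)$ by $ze_1(z)$ and fixes $e_2(z)$. Exchanging the matrix indices $2$ and $3$ gives $\phi_2$ and $X_2$. The objects $X_1,X_2$ are invertible, non-isomorphic and of order one. So $X_1\oplus X_2$ is a quotient of $B_1$.

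\smallskip
\noindent\textbf{Step 2:} The form of $X_i$.

The degree zero part of $A$ is $\CC[Q]$, so $W_0=\CC\one$. Hence $\phi_i\in J_i+\xi_i+\mathfrak c$ for some $J_i\in W_1$. The weights of $X_i$ lie in $Q$. It follows that $X_i=Z_i\otimes\Pi_{p_i}$, where $Z_i$ is the spectral flow of $W$ along $J_i$.

Put $s=e_1/e_2$. In the Poisson algebra $R_A$,
\[
J_1=-\xi_1-sE_{23},\qquad J_2=-\xi_2-s^{-1}E_{32}.
\]
Both Poisson commute with $s$. Their bracket is therefore the matrix commutator
\[
[E_{22}-sE_{23},\,E_{33}-s^{-1}E_{32}]=J_1-J_2 .
\]
Since $W_1$ embeds in $R_A$, the element $G=J_1-J_2$ satisfies $[G,J_1]=G$ in the Lie algebra $W_1$. The inner automorphism $\exp(-G_0)$ maps $J_1$ to $J_2$ and preserves the isomorphism class of every module. Thus $Z_1\cong Z_2=:Z$.

\smallskip
\noindent\textbf{Step 3:} The braiding.

The double braiding of $X_i$ with itself is trivial, because $\phi_i$ has integral level. So $q_{ii}=\pm1$. The value $+1$ would make $\mathfrak B(X_i)$ a polynomial ring, contrary to Proposition \ref{prop:nichols}. Hence $q_{ii}=-1$. Since $Z_1\cong Z_2$ and $\langle p_i,p_j\rangle=-k(\delta_{ij}-\frac13)$, we get
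\[
q_{12}q_{21}=q_{11}^2\exp\bigl(2\pi i\langle p_1,p_2-p_1\rangle\bigr)=\exp(2\pi ik)=-1 .
\]
This is the braiding of Cartan type $A_2$ with parameter $-1$. Its Nichols algebra has the basis $x_1^a[x_1,x_2]^bx_2^c$ with $a,b,c\in\{0,1\}$, where the bracket is the braided commutator. Its top degree is $4=2\ell$. Proposition \ref{prop:nichols} and Theorem \ref{thm:main} finish the proof.
\end{proof}

\end{document}
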